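# The Steinitz constant of the maximum norm is Θ(√d)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every zero-sum family of vectors in $[-1,1]^d$ can be ordered so that all partial sums have maximum norm $O(\sqrt d)$, whatever the number of vectors. This settles the $\ell_\infty$ Steinitz conjecture. The same bound follows for every norm whose unit ball is a zonoid, in particular for $\ell_p^d$ uniformly in $2\le p\le\infty$.

## 1. Introduction

The *Steinitz constant* $S(\mathcal X)$ of a $d$-dimensional normed space $\mathcal X$ is the least $S$ with the following property: every finite zero-sum family in the unit ball has an ordering in which all partial sums have norm at most $S$. The conjecture $S(\ell_\infty^d)=O(\sqrt d)$ is recorded by Bárány [3] and by Eisenbrand and Weismantel [6], who describe the whole range $p\ge2$ as wide open.

**Previous results.**

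- Grinberg and Sevastyanov [7] proved $S(\mathcal X)\le d$ for every norm.
- For $n$ vectors in $\ell_\infty^d$, Banaszczyk [2] obtained $O(\sqrt{d\log n})$.
- The prefix bound of Altschuler and Tikhomirov [1], combined with Chobanyan's reduction [5], gives $O_\eta(\sqrt d)$ when $n\le\exp(c_\eta d/\log^{2+\eta}d)$.
- A 2026 preprint of OpenAI [8] proves the Euclidean conjecture $S(\ell_2^d)=O(\sqrt d)$. By norm comparison this gives $O(d^{1-1/p})$ for $p>2$, hence only $O(d)$ for $\ell_\infty^d$.

To our knowledge, even $S(\ell_\infty^d)=o(d)$ was open.

**Theorem 1.** There is an absolute constant $C$ with the following property. For all $d,n$ and all $v_1,\dots,v_n\in[-1,1]^d$ with $\sum_s v_s=0$, some permutation $\pi$ satisfies
$$\max_{k\le n}\Big\|\sum_{s\le k}v_{\pi(s)}\Big\|_\infty\le C\sqrt d .$$

**Corollary 2.** If the unit ball of $\mathcal X$ is a zonoid, then $S(\mathcal X)=O(\sqrt d)$. Moreover, $S(\ell_p^d)=\Theta(\sqrt d)$ for all $2\le p\le\infty$, with absolute constants.

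We do not claim an efficient algorithm, or the analogous bound for signing a sequence in a prescribed order.

**Method.** One step of our proof resembles the idea of Chewi, Gerber, Rigollet and Turner [4]: replace signs by jointly Gaussian coefficients, and design their covariance. They constrain the diagonal of the covariance. We instead keep the covariance below the identity and constrain its determinant, so that the Gaussian solution can be rounded by partial colouring.

The order is built by repeatedly splitting a set into an earlier and a later part. Most of the rounding error of a split can be cancelled by biasing later splits. Our covariance (Section 3) makes the squared size of the remainder at most the drop of a potential of total size $O(d)$. A projection makes each remainder almost orthogonal to all later motion, so the remainders add in squares. Finally, we double the weight of a coordinate whenever it has moved too far. This turns the Euclidean estimate into a bound on every coordinate.

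## 2. Preliminaries and the potential

Rescale so that $\|v_s\|_\infty\le d^{-1/2}$. We must bound all partial sums by a constant.

We fix three constants in this order: a large integer $n_0$, a small $\delta>0$, and a large $L$. The symbols $C,\lesssim,\asymp$ may depend only on $n_0$. The symbols $C_\delta,\lesssim_\delta$ may also depend on $\delta$, but never on $L$.

For $A,T\subseteq[n]$ and $w\in\mathbb R^A$, write
$$Vw=\sum_s w_sv_s,\qquad Z(A)=V[-1,1]^A,\qquad G_T=\sum_{s\in T}v_sv_s^{\mathsf T}.$$
A *metric* is a matrix $H=\operatorname{diag}(h_i)$ with $h_i\in\{1,2,4,\dots\}$. It is *admissible* if $\sum_ih_i^{100/101}\le8d$. Put $|x|_H^2=x^{\mathsf T}Hx$ and
$$\operatorname{Box}(H)=\{\zeta:|\zeta_i|\le h_i^{-1/202}\ \forall i\},\qquad \mathcal R_H(D)=\{\zeta\in\operatorname{Box}(H):|\zeta|_H^2\le D\}.$$

### 2.1 Standard tools

Let $\gamma$ denote standard Gaussian measure.

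- **(T1)** (Royen [11].) A centred Gaussian measure of a countable intersection of closed symmetric convex sets is at least the product of their measures.
- **(T2)** For convex sets $K_i$ and a finite probability vector $(p_i)$, we have $\gamma(\sum p_iK_i)\ge\prod\gamma(K_i)^{p_i}$ (Prékopa). Decreasing the covariance of a centred Gaussian does not decrease the measure of a symmetric convex set (Anderson).
- **(T3)** (Reis–Rothvoss [9].) For each $\alpha>0$ there is $C(\alpha)$ such that the following holds. Let $K\subseteq\mathbb R^N$ be symmetric and convex with $\gamma(K)\ge e^{-\alpha N}$. Let $u\in[0,1]^N$, and let $E$ be a subspace of dimension at least $N/2$. Then some $c\in C(\alpha)K\cap E$ has $u+c\in[0,1]^N$, with at least $N/4$ coordinates of $u+c$ in $\{0,1\}$.
- **(T4)** If $G\sim N(0,\sigma^2)$, then $-\log\mathbb P(|G|\le b)\lesssim\min(\sigma^2/b^2,\sigma^4/b^4)$.

### 2.2 Concave closure

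Let $f$ be a nondecreasing set function on $[n]$, and let $w\in\mathbb R_+^n$. The *concave closure* of $f$, familiar from submodular optimization, is
$$\hat f(w)=\max\{\mathbb Ef(S):S\text{ a random set with }\mathbb P(s\in S)\le w_s\ \forall s\}.$$
It is continuous, concave and nondecreasing, and $\hat f(1_A)=f(A)$.

**Lemma 3.** For each $w\in\mathbb R_+^A$ there is $a\in\mathbb R_+^A$ with the following property. If $f^*\ge f(A)$, $\varepsilon\in[0,1]$, $w'\in\mathbb R_+^A$ and $\langle a,w'\rangle\le(1-\varepsilon)\langle a,w\rangle+\varepsilon\|a\|_\infty$, then
$$f^*-\hat f(w')\ge(1-\varepsilon)\big(f^*-\hat f(w)\big).$$

*Proof.* LP duality gives $a_0\in\mathbb R$ and $a\ge0$ such that $f(S)\le a_0+\langle a,1_S\rangle$ for all $S\subseteq A$, and $\hat f(w)=a_0+\langle a,w\rangle$. Since $f$ is nondecreasing, truncating each $a_s$ at $f(A)-a_0\ge0$ preserves feasibility, and hence optimality. So we may assume $\|a\|_\infty\le f^*-a_0$. Now use $\hat f(w')\le a_0+\langle a,w'\rangle$. ∎

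### 2.3 The potential

For a metric $H$ and $j\in\mathbb Z$, define
$$\Lambda_j(S)=\max_{T\subseteq S}\big[\log\det(I+2^{-j}HG_T)-|T|\big].$$
Let $\lambda_j=\delta2^{-|j|/10}$. Let $\omega_j=2^{50j}$ for $j\ge0$, and $\omega_j=2^{-|j|/5}$ for $j<0$. Set
$$\varphi_H(A)=\sum_{j\in\mathbb Z}\frac{\omega_j}{\lambda_j}\,\hat\Lambda_j(\lambda_j1_A).$$
This set function is nonnegative and nondecreasing.

**Lemma 4.** Let $n_j=Cd\,2^{-100j}$ for $j\ge0$ and $n_j=Cd\,2^{|j|/100}$ for $j<0$, with $C$ large enough. (This sequence is used only here and in Lemma 5, and is unrelated to the constant $n_0$.)

(a) If $H$ is admissible, every maximizer $T$ in the definition of $\Lambda_j(S)$ has $|T|\le n_j$. Also $\varphi_H\le\Phi:=C_\delta d$.

(b) If $H_1\le H_2\le\cdots$ are admissible, then $\sum_\rho\max_A\big(\varphi_{H_{\rho+1}}(A)-\varphi_{H_\rho}(A)\big)\lesssim_\delta d$.

*Proof.* Let $\alpha=100/101$ if $j\ge0$, and $\alpha=1/101$ if $j<0$. Let $k=|T|$, so that $(G_T)_{ii}\le k/d$. Hadamard's inequality and $\log(1+z)\le z^\alpha/\alpha$ give
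$$k\le\log\det(I+2^{-j}HG_T)\le\alpha^{-1}\sum_i(2^{-j}h_ik/d)^\alpha\lesssim d\,(2^{-j}k/d)^\alpha .$$
Hence $k\le n_j$. Also
$$\sum_i(2^{-j}h_in_j/d)^\alpha\lesssim n_j,\tag{1}$$
so $\Lambda_j\lesssim n_j$. Since $\sum_j\omega_jn_j/\lambda_j\lesssim d/\delta$, part (a) follows.

For positive semidefinite $P,Q$ we have $\det(I+P+Q)\le\det(I+P)\det(I+Q)$. Hence passing from $H$ to an admissible $H'\ge H$ increases $\Lambda_j$ by at most
$$\alpha^{-1}\sum_{i:h_i'\ne h_i}(2^{-j}h_i'n_j/d)^\alpha .$$
Along the chain, the terms belonging to each $i$ grow geometrically. By (1), the total increase is $\lesssim n_j$. Summing over $j$ proves (b). ∎

## 3. A Gaussian signing

In the next lemma, $F$ is the set of vectors still to be rounded, and $K$ is a set of vectors available for cancelling the error.

**Lemma 5.** Let $H$ be admissible. Let $K,F\subseteq A$ be disjoint, with $N=|F|\ge1$. Let $\theta\in[0,2/3]$ and $t\ge1$. Suppose $0<D\le2\Phi$ and
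$$\varphi_H(A)-\hat\varphi_H(\theta1_{K\cup F})\le D.$$
Put $\eta=\min(D/N,N/D)^{1/1000}$. Then
$$\gamma\Big\{c\in\mathbb R^F:\ Vc\in\eta\big(C\delta\theta Z(K)+C_\delta t^{600}\mathcal R_H(D)\big)\Big\}\ge e^{-C\eta N/t}.$$

*Proof.* **Step 1: sparse spanning sets.** Define
$$\operatorname{lev}_j(v\mid T)=\min_{y\in\mathbb R^T}\big(2^{-j}|v-Vy|_H^2+|y|^2\big)=v^{\mathsf T}(2^jH^{-1}+G_T)^{-1}v .$$
Adding $v$ to $T$ multiplies $\det(I+2^{-j}HG_T)$ by $1+\operatorname{lev}_j(v\mid T)$.

For each $j$, take a random set $S_j$ attaining $\hat\Lambda_j(\theta\lambda_j1_{K\cup F})$. When $n_j<1$, take $S_j=\emptyset$. Start from a maximizer $T\subseteq S_j$. Add elements of $F$ of leverage greater than $7$ to it, one at a time, for as long as possible. Let $k_j$ be the number added. Each addition raises the objective by at least $\log8-1>1$.

Consider the random set obtained from $S_j$ by adjoining all these elements with probability $\lambda_j/3$. Its marginals are at most $\lambda_j$, so
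$$\hat\Lambda_j(\lambda_j1_A)-\hat\Lambda_j(\theta\lambda_j1_{K\cup F})\ge\lambda_j\mathbb Ek_j/3 .$$
Jensen's inequality gives $\hat\varphi_H(w)\le\sum_j(\omega_j/\lambda_j)\hat\Lambda_j(\lambda_jw)$. Therefore $\mathbb Ek_j\le3D/\omega_j$.

Let $T_j$ and $E_j$ be the parts of the enlarged maximizer that lie in $K$ and in $F$, respectively. Then
$$\mathbb P(s\in T_j)\le\theta\lambda_j,\qquad|T_j|\le n_j,\qquad\mathbb E|E_j|\le\lambda_jN+3D/\omega_j,\tag{2}$$
and $\operatorname{lev}_j(v_s\mid T_j\cup E_j)\le7$ for every $s\in F$.

**Step 2: a quadratic form.** Fix $j_0\in\mathbb Z$, to be chosen in Step 4. Put
$$\ell=|j_0|,\qquad M=2^{\ell/100},\qquad\tau=2^{j_0}M,\qquad J=\{j_0\}\cup\{j:j\ge\ell\},$$
and assume
$$D/\omega_{j_0}\lesssim N/M^2.\tag{3}$$
Only finitely many of the sets $S_j$, $j\in J$, are nontrivial, so they live on a finite probability space. For each outcome, define a quadratic form on $\mathbb R^F$ by
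$$Q(c)=\min\Big\{|\zeta|_H^2+\sum_{j\in J}2^j|y_j|^2:\ Vc=\zeta+\sum_{j\in J}Vy_j,\ \ y_j\in\mathbb R^{T_j}\Big\}.$$
The minimizers $\zeta$ and $y_j$ are linear in $c$. Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $Q$.

Fix $j\in J$. For $s\in F$, write $v_s=r_s+Vy^s+V\tilde y^s$, where $y^s\in\mathbb R^{T_j}$, $\tilde y^s\in\mathbb R^{E_j}$ and $|r_s|_H^2+2^j|y^s|^2\le7\cdot2^j$. The subspace $\{c:\sum c_s\tilde y^s=0\}$ has codimension at most $|E_j|$. On this subspace,
$$Q(c)\le\Big|\sum c_sr_s\Big|_H^2+2^j\Big|\sum c_sy^s\Big|^2,$$
and the right side is a form of trace at most $7\cdot2^jN$. By Courant–Fischer,
$$\sum_{i>|E_j|}\mu_i\le7\cdot2^jN,\qquad\text{and hence}\qquad\#\{i:\mu_i>4^j\}\le|E_j|+7\cdot2^{-j}N .$$

Let $\Theta=\log\det(I+Q/\tau)$. For $i>|E_{j_0}|$ use $\log(1+\mu_i/\tau)\le\mu_i/\tau$. For the other $i$ use
$$\log(1+\mu_i/\tau)\lesssim\ell+1+\#\{j\ge\ell:\mu_i>4^j\}.$$
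This gives
$$\Theta\lesssim N/M+(\ell+1)|E_{j_0}|+\sum_{j\ge\ell}\big(|E_j|+2^{-j}N\big).$$
By (2) and (3), $\mathbb E\Theta\lesssim N/M$.

**Step 3: the correlated Gaussian.** Fix an outcome and let $c\sim N(0,(I+Q/\tau)^{-1})$. The vector $U=(H^{1/2}\zeta,(2^{j/2}y_j)_{j\in J})$ satisfies $|U|^2=Q(c)$. Its covariance has nonzero eigenvalues $\mu_i/(1+\mu_i/\tau)$. So this covariance is at most $\tau I$ and has trace at most $\tau\Theta$.

Let $\sigma^2$ be a deterministic bound on all the variances $\operatorname{Var}\zeta_i$. We can always take $\sigma^2=\tau$. If $j_0\ge0$, we can instead take
$$\sigma^2=C\big(N/d+M2^{-100\ell}\big).\tag{4}$$
Indeed, $\zeta=Vc-\sum_jVy_j$, where $\operatorname{Cov}c\preceq I$, $\operatorname{Cov}\big((y_j)_j\big)\preceq MI$, and $\sum_{j\in J}|T_j|\lesssim d2^{-100\ell}$.

Put $\beta=(\tau\sigma^2)^{1/4}$, and impose three families of slab constraints.

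1. The coordinates of $U$ in an orthonormal basis of its range have modulus at most $\sqrt\tau$. This implies $|\zeta|_H^2\le\tau N$.
2. All entries of each $2^{j/2}y_j$ have modulus at most $\sqrt\tau$. This implies $\|y_j\|_\infty\le\sqrt M$.
3. $\zeta\in\beta\operatorname{Box}(H)$.

By (T4), the negative log-probabilities of the slabs in each family sum to $\lesssim\Theta$. For the first two families this is the trace bound. For the third, use
$$\sum_i\frac{(\operatorname{Var}\zeta_i)^2h_i^{4/202}}{\tau\sigma^2}\le\frac1\tau\sum_ih_i\operatorname{Var}\zeta_i\le\Theta .$$
By (T1), all the constraints hold with probability at least $e^{-C\Theta}$.

The standard Gaussian density is everywhere at least $e^{-\Theta/2}$ times the density of $c$. So, with $W=\{\zeta\in\beta\operatorname{Box}(H):|\zeta|_H^2\le\tau N\}$,
$$\gamma\Big\{c:Vc\in\sqrt M\sum_{j\in J}Z(T_j)+W\Big\}\ge e^{-C\Theta}.$$
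Now average these convex sets over the outcomes, using (T2). By (2), the Minkowski average of $Z(T_j)$ lies in $\theta\lambda_jZ(K)$. Also $\sum_{j\in J}\lambda_j\lesssim\delta M^{-10}$. Hence
$$\gamma\{c:Vc\in C\delta\theta M^{-1}Z(K)+W\}\ge e^{-CN/M}.$$

**Step 4: the choice of $j_0$.** Let $x=D/N$. It remains to arrange (3), together with
$$1/M\lesssim\eta/t,\qquad\max\big(\beta,\sqrt{\tau/x}\big)\lesssim_\delta t^{600}\eta .\tag{5}$$

Suppose first that $x\le t^{-100}$. Take $j_0=-\ell$ with $2^\ell\asymp x^{-2}$, and take $\sigma^2=\tau$. Then $M\asymp x^{-1/50}$, $D/\omega_{j_0}\asymp Nx^{3/5}$ and $\beta^2=\tau\asymp x^{1.98}$. So (3) and (5) hold.

Otherwise put $z=xt^{1200}$, so that $z\ge t^{1000}\max(x,1/x)$. Take $j_0=\ell$ with $2^\ell\asymp z^{1/10}$. Then
$$M\asymp z^{1/1000},\qquad D/\omega_{j_0}\lesssim Nz^{-4},\qquad\tau/x\asymp t^{1200}z^{-0.899}.$$
Since $D\lesssim_\delta d$, (4) gives $\sigma^2\lesssim_\delta1/x$, so $\beta^4\lesssim_\delta\tau/x$. Again (3) and (5) hold. ∎

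## 4. Rounding one split

A *test* is a triple $(H,\kappa,a)$, where $H$ is admissible, $\kappa\in[0,1]^A$ and $a\in\mathbb R_+^A$. Products and quotients of coefficient vectors are taken entrywise.

**Lemma 6.** Let $A\ne\emptyset$, let $u\in(0,1)^A$, and let $(H_m,\kappa^m,a^m)_{m\ge1}$ be tests. There is a partition $A=A_1\sqcup P\sqcup A_0$ with $1\le|P|\le n_0$ such that the following hold. For both pairs $(B,u')=(A_1,u)$ and $(B,u')=(A_0,1-u)$, for all $m$, and for all $\theta\in[0,2/3]$,
$$V\big((1_B-u')\kappa^m\big)\in C\delta\theta Z(B)+C_\delta m^{1200}\,\mathcal R_{H_m}\big(\varphi_{H_m}(A)-\hat\varphi_{H_m}(\theta1_B)\big),\tag{6}$$
$$\langle1_B-u',a^m\rangle\le4m\|a^m\|_\infty\,\mathbf 1\{4m>n_0\}.\tag{7}$$

*Proof.* Fix $s_0\in A$. We change $u$ in rounds, never changing $u_{s_0}$. In a given round, let $F$ be the set of fractional coordinates and let $N=|F|$.

Consider all triples $(K,m,D)$ in which $K$ is either the set of coordinates currently equal to $1$ or the set of those equal to $0$, $m\ge1$, and $D\le2\Phi$ is an integer power of two. For each triple, let $\theta_D$ be the least $\theta\in[0,2/3]$ that satisfies the hypothesis of Lemma 5 for $H_m$. Skip the triple if there is no such $\theta$.

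Apply Lemma 5 with $\theta=\theta_D$ and $t=m^2$, and take the set of those $c\in\mathbb R^F$ for which $\kappa^mc$ lies in the resulting body. By Anderson's inequality, this set has measure at least $e^{-C\eta N/m^2}$. Since $\sum_D\eta\lesssim1$ and $\sum_mm^{-2}<\infty$, (T1) shows that the intersection $\mathcal K$ of all these sets satisfies $\gamma(\mathcal K)\ge e^{-CN}$.

If $N>n_0$, apply (T3) to $\mathcal K$ and the subspace
$$\{c:\ c_{s_0}=0,\ \langle a^m,c\rangle=0\text{ for }m\le N/4\}.$$
This moves $u$ by an element of $C\mathcal K$, and leaves at most $3N/4$ fractional coordinates.

If $N\le n_0$, stop. Put $P=F$, and let $A_1$ and $A_0$ be the sets of coordinates equal to $1$ and to $0$. For $B=A_1$, make one last move that sets the coordinates in $P$ to $0$. For $B=A_0$, the last move sets them to $1$ instead. A symmetric convex set lies in a slab whose half-width is its inradius. So $\mathcal K$, which now has measure at least $e^{-Cn_0}$, contains a ball of radius $1/C$. Both last moves therefore lie in $C\mathcal K$.

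To prove (6), fix $B,m,\theta$. Let $D\le2\Phi$ be a power of two that is at least the argument of $\mathcal R$ in (6). In every round, the set $K$ on the side of $B$ satisfies $K\subseteq B\subseteq K\cup F$, so $\theta_D\le\theta$. Since $N$ decreases geometrically, the values of $\eta$ for this $D$ sum to $O(1)$ over the rounds. Summing the moves gives (6) with $\mathcal R_{H_m}(D)$. Take the least such $D$, or let $D\to0$ if the argument is zero.

To prove (7), note that $\langle a^m,u\rangle$ is preserved in every round with $N\ge4m$, and that the last move does not increase the left side of (7). This settles the case $4m\le n_0$. In general, once $N<4m$, fewer than $4m$ coordinates change, each by at most $1$. ∎

## 5. The construction

Put
$$\theta_m=\tfrac43\,2^{-m},\qquad c_m=\tfrac54-\tfrac1{20}2^{-m/2},\qquad\varepsilon_m=\tfrac1{200}2^{-m/2}.$$
Then $1.2\le c_m\le1.25$, $c_m\le(1-2\varepsilon_m)c_{m+1}$, and $\prod_m(1-\varepsilon_m)\ge1/2$. Choose $n_0\ge4$ so that $64m2^{-m}\le\varepsilon_m$ whenever $16m>n_0$.

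### 5.1 Segments

A *segment* is a set $A$ that will occupy consecutive positions in the order. Its two endpoints are the partial sums just before and just after it. One endpoint, $p$, is called *old*. The other, $q$, is called *fresh*.

We write all formulas for the case $q=p+V1_A$. In the other case, replace $V$ by $-V$, which changes neither $Z$ nor $\varphi$. A segment carries the following data.

**(D1)** Two metrics $H^-\le H$, and an *anchor* $\alpha\in\mathbb R^d$.

**(D2)** A *centre* $x_q\in\mathbb R^d$ and a *level* $\varphi^*\ge\varphi_H(A)$ such that, for all $\theta\in[0,2/3]$,
$$q-x_q\in C\delta\theta Z(A)+C_\delta\mathcal R_H\big(\varphi^*-\hat\varphi_H(\theta1_A)\big).$$
The constants here are those of (6) with $m=2$.

**(D3)** A *plan* for future cuts near $p$. For each $m\ge1$, it consists of weights $w^m\in\mathbb R_+^A$, a target $X^m$ and an error $\zeta^m$, with
$$p+Vw^m=X^m+\zeta^m.$$
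Moreover, there is $g\in[0.99,1.01]^A$ such that
$$|2^mw_s^m/g_s-1|\le(1+2^{-m})/400\qquad\text{for all }m,s.\tag{8}$$

The root segment has $A=[n]$ and $H^-=H=I$. Its level is $\varphi^*=\varphi_I([n])$, and its weights are $w^m=2^{-m}1_A$. All of $p,q,x_q,\alpha,X^m,\zeta^m$ are zero.

### 5.2 Splitting a nonempty segment

We assume for now that all metrics that occur are admissible. This is verified in Section 6.

**Step 1: choose a fractional cut.** Let $\mathcal Z=\delta Z(A)\cap\operatorname{Box}(H^-)$. Let $\zeta=\zeta^1+Vy$, with $\|y\|_\infty\le\delta$, minimize $|\cdot|_{H^-}$ over $\zeta^1+\mathcal Z$. Put
$$u=w^1+y,\qquad x=p+Vu=X^1+\zeta .$$
For small $\delta$, both $w^1$ and $u$ lie in $[0.49,0.51]^A$. Optimality gives $\langle H^-\zeta,\zeta^1\pm z-\zeta\rangle\ge0$ for all $z\in\mathcal Z$. Hence
$$|\zeta|_{H^-}\le|\zeta^1|_{H^-},\qquad|\langle H^-\zeta,z\rangle|\le|\zeta^1|_{H^-}^2\quad\text{for all }z\in\mathcal Z.\tag{9}$$

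**Step 2: update the metric.** Obtain $(H^+,\alpha^+)$ from $(H,\alpha)$ as follows. For every $i$ with $|x_i-\alpha_i|\ge Lh_i^{-1/202}$, double $h_i$ and reset $\alpha_i$ to $x_i$.

**Step 3: prepare a plan on each side.** On the side of $p$, put $u'=u$ and $H'=H^-$. For $m\ge2$, let $\bar w^m=w^m$, with its existing target and error.

On the side of $q$, put $u'=1-u$ and $H'=H$. For $m\ge1$, use (D2) at $\theta=\theta_{m+1}$ to write $q-x_q=Vy^m+r^m$. Set
$$\bar w^{m+1}=2^{-m}(1-u)+(1-2^{-m})y^m .$$
Then
$$q-V\bar w^{m+1}=\big[(1-2^{-m})x_q+2^{-m}x\big]+(1-2^{-m})r^m.\tag{10}$$
The bracket is the target of $\bar w^{m+1}$, and the last term is its error.

On both sides $2^m\bar w^m\in[0.97,1.03]^A$, and therefore $c_m\bar w^m\le\theta_m1_A$.

**Step 4: round.** Apply Lemma 6 to $u$ with the following tests.

- Test 1 is $(H,1_A,a)$, where $a$ is given by Lemma 3 for $\varphi_{H^-}$ at $c_1w^1$.
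- Test 2 is $(H^+,1_A,0)$.
- For $m\ge1$, tests $2m+1$ and $2m+2$ are $(H',\kappa,a\kappa)$, one for each side. Here $\kappa=2^{m-1}\bar w^{m+1}/u'\le1$, and $a$ is given by Lemma 3 for $\varphi_{H'}$ at $c_{m+1}\bar w^{m+1}$.

Place $A_1$ next to $p$ and $A_0$ next to $q$. Place $P$ between them, in any order.

**Step 5: define the children.** The *continuing child* is $A_1$, with old endpoint $p$ and data $(H^-,H,\alpha)$. The *switching child* is $A_0$, with old endpoint $q$ and data $(H,H^+,\alpha^+)$.

In both children, the fresh endpoint is the one next to $P$. Its centre is $x$, and its level is $\varphi(A)$ computed in the child's second metric. Tests 1 and 2 give (D2).

To define the plan of a child $B$, apply (6) with $\theta=\theta_m$ to the test for its side. This gives
$$V\big((1_B-u')\bar w^{m+1}/u'\big)=Vy+r,$$
where $y\in\mathbb R^B$, $\|y\|_\infty\le C\delta4^{-m}$, and
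$$r\in C_\delta2^{-m}m^{1200}\,\mathcal R_{H'}\big(\varphi_{H'}(A)-\hat\varphi_{H'}(\theta_m1_B)\big).\tag{11}$$
Define $w_B^m=1_B\bar w^{m+1}/u'-y$. It keeps the target of $\bar w^{m+1}$, and the error changes by $\pm r$.

We check (8) for the children. For the continuing child, take $g_B=g/(2u)$, which lies in $[0.99,1.01]$ for small $\delta$. Then $2^mw_B^m/g_B$ differs from $2^{m+1}w^{m+1}/g$ by at most $C\delta2^{-m}\le2^{-m-1}/400$. For the switching child, take $g_B=1$, and the deviation is at most $C\delta$. In both cases $c_mw_B^m\le\theta_m1_B$.

### 5.3 Two consequences of the scalar tests

For both children $B$ we have $u'\le c_1w^1$. Test 1, (7), and Lemma 3 with $\varepsilon=0$ therefore give
$$\varphi_{H^-}(B)\le\hat\varphi_{H^-}(c_1w^1).\tag{12}$$

For the tests of scale $m$, (7) and the choice of $n_0$ give
$$\langle a,c_mw_B^m\rangle\le c_m(1+C\delta2^{-m})\Big(\langle a,\bar w^{m+1}\rangle+\frac{\varepsilon_m}2\|a\|_\infty\Big).$$
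For small $\delta$, the right side is at most $(1-\varepsilon_m)\langle a,c_{m+1}\bar w^{m+1}\rangle+\varepsilon_m\|a\|_\infty$. By Lemma 3, for every $f^*\ge\varphi_{H'}(A)$,
$$f^*-\hat\varphi_{H'}(c_mw_B^m)\ge(1-\varepsilon_m)\big(f^*-\hat\varphi_{H'}(c_{m+1}\bar w^{m+1})\big).\tag{13}$$

We now fix $\delta$ small enough for all of the above.

## 6. Analysis

Consider any split, together with the chain of segments $A^{(0)}\supset A^{(1)}\supset\cdots$ that leads from the root to its switching child. Let $x^{(k)}$ and $\zeta^{(k)}$ be the cut and the error produced in Step 1 at $A^{(k)}$. For $k<0$, put $A^{(k)}=[n]$ and $x^{(k)}=0$.

Put $k_1=0$, and let $k_2<\dots<k_{R+1}$ be the indices of the switching children in the chain. *Run* $\rho$ consists of the indices $k_\rho\le k<k_{\rho+1}$. All its segments carry the same pair of metrics, which we call $(H_\rho,H_{\rho+1})$. Put
$$x_\rho'=x^{(k_\rho-2)},\qquad x_\rho=x^{(k_\rho-1)}.$$
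Thus $H_{\rho+1}$ is obtained from $H_\rho$ by applying Step 2 to the point $x_\rho$. The cut of the split under consideration is $x_{R+1}$.

**Proposition 7.** Let $L$ be large enough in terms of $\delta$. Suppose all metrics used in the splits of this chain are admissible. Then $\|x_{R+1}\|_\infty\lesssim L$, and the entries of $H_{R+1}$ satisfy $\sum_ih_i^{100/101}\le2d$.

*Proof.* **(a) The errors have total energy $\lesssim_\delta d$.** Define
$$D_\rho=\varphi_{H_\rho}(A^{(k_\rho-2)})-\varphi_{H_\rho}(A^{(k_{\rho+1})}).$$
We claim that for every $k$ in run $\rho$, the error $\zeta^1$ of $A^{(k)}$ lies in $C_\delta\mathcal R_{H_\rho}(D_\rho)$.

Follow the corresponding weights from their creation, in (10) or at the root, until they become $w^1$ at $A^{(k)}$. Their index $m$ drops by one at each split, and the metric $H'$ is always $H_\rho$. The level used in (10) is $f^*=\varphi_{H_\rho}(A^{(k_\rho-2)})$.

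At each stage, call $f^*-\hat\varphi_{H_\rho}(c_mw^m)$ the *gap*. By (13) and (12), every gap is at most
$$2\big(f^*-\varphi_{H_\rho}(A^{(k+1)})\big)\le2D_\rho.$$
Since $c_mw^m\le\theta_m$, the arguments of $\mathcal R$ in (D2) and (11) are at most the corresponding gaps. The coefficients in (11) are summable over $m$. This proves the claim.

By Step 1, we also have $\zeta^{(k)}\in C_\delta\mathcal R_{H_\rho}(D_\rho)$.

Since $k_{\rho+3}-2\ge k_{\rho+1}$, the sum of the $D_\rho$ over a residue class modulo $3$ telescopes, apart from the changes of metric. Lemma 4 therefore gives
$$\sum_{\rho\le R}D_\rho\lesssim_\delta d.\tag{14}$$

**(b) Consecutive cuts are close.** By (10), for $k$ in run $\rho$ and $m=k-k_\rho+1$,
$$x^{(k)}=(1-2^{-m})x_\rho'+2^{-m}x_\rho+\zeta^{(k)}.\tag{15}$$
This formula also holds for $m=0$ if the error term is omitted. Let $\xi_\rho$ and $\xi_\rho'$ be the error terms in the resulting formulas for $x_{\rho+1}$ and $x_{\rho+1}'$. Then $e_\rho=x_\rho-x_\rho'$ satisfies $e_1=0$ and
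$$e_{\rho+1}=-2^{-(k_{\rho+1}-k_\rho)}e_\rho+\xi_\rho-\xi_\rho'.$$

We have $H_{\rho+1}\le2H_\rho$. So induction gives $e_\rho\in C_\delta\operatorname{Box}(H_\rho)$. Also, with $H_0=I$,
$$|e_{\rho+1}|_{H_\rho}\le2^{-1/2}|e_\rho|_{H_{\rho-1}}+C_\delta\sqrt{D_\rho}.$$
Consequently,
$$\sum_{\rho\le R}|e_{\rho+1}|_{H_\rho}^2\lesssim_\delta d,\qquad[x_{\rho+1}',x_{\rho+1}]\subseteq x_\rho+C_\delta\operatorname{Box}(H_\rho).\tag{16}$$

**(c) Later motion stays in a box.** After the update at $x_\rho$, the point $x_\rho$ lies within $L\operatorname{Box}(H_{\rho+1})$ of the anchor. By (16), for large $L$, each reset moves $\alpha_i$ by at most $2Lh_i^{-1/202}$. Each reset also doubles $h_i$. Summing a geometric series gives
$$x_{R+1}-x_\rho\in CL\operatorname{Box}(H_\rho)\qquad(1\le\rho\le R).\tag{17}$$
Taking $\rho=1$ proves $\|x_{R+1}\|_\infty\lesssim L$.

**(d) The errors add in squares.** Define points $y_\rho\in[x_{\rho+1}',x_{\rho+1}]$ backwards, starting from $y_R=x_{R+1}$. By (15), we can write $y_\rho=y_{\rho-1}+\nu_\rho$, where $y_{\rho-1}\in[x_\rho',x_\rho]$ and $\nu_\rho\in[\xi_\rho',\xi_\rho]$. Then $y_0=0$. Put $F_\rho=y_R-y_\rho$.

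Let $\zeta^{(k)}$ be a nonzero one of $\xi_\rho,\xi_\rho'$. Then $k$ is in run $\rho$, and $x^{(k)}\in\{x_{\rho+1}',x_{\rho+1}\}$. Decompose
$$F_\rho=(x_{R+1}-x^{(k)})+(x^{(k)}-y_\rho).$$
Both $x_{R+1}$ and $x^{(k)}$ equal the partial sum before $A^{(k)}$ plus an element of $V[0,1]^{A^{(k)}}$. So the first term lies in $Z(A^{(k)})$. By (16) and (17), it also lies in $CL\operatorname{Box}(H_\rho)$. Hence it lies in $(CL/\delta)\mathcal Z$, where $\mathcal Z$ is the set used in Step 1 at $A^{(k)}$.

The second term is a multiple of $e_{\rho+1}$, with coefficient in $[-1,1]$. Applying (9) to the first term and Cauchy–Schwarz to the second gives
$$|\langle H_\rho\nu_\rho,F_\rho\rangle|\lesssim_\delta LD_\rho+|e_{\rho+1}|_{H_\rho}^2 .$$

Since $F_{\rho-1}=F_\rho+\nu_\rho$ and $|\nu_\rho|_{H_\rho}^2\lesssim_\delta D_\rho$, the same upper bound holds for $|F_{\rho-1}|_{H_\rho}^2-|F_\rho|_{H_\rho}^2$. Sum over $\rho$, using $F_R=0$, (14) and (16):
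$$|F_0|^2+\sum_{\rho=1}^RF_\rho^{\mathsf T}(H_{\rho+1}-H_\rho)F_\rho\lesssim_\delta Ld.\tag{18}$$

**(e) Each heavy coordinate uses energy.** Suppose the $i$-th entry of $H_{R+1}$ is $h_i=2^r$ with $r\ge1$. Let its last doubling be caused by $x_\rho$, and the previous one by $x_{\rho'}$. If $r=1$, take $\rho'=0$ and $x_0=0$.

By Step 2, $|x_\rho(i)-x_{\rho'}(i)|\ge Lh_i^{-1/202}$. By (16), replacing $x_\rho,x_{\rho'}$ by $y_\rho,y_{\rho'}$ changes this difference by at most $C_\delta h_i^{-1/202}$. So for large $L$,
$$|F_\rho(i)-F_{\rho'}(i)|\ge\tfrac12Lh_i^{-1/202}.$$
Both $F_\rho(i)^2$ and $F_{\rho'}(i)^2$ occur in (18) with coefficient at least $h_i/4$. Thus coordinate $i$ contributes at least $L^2h_i^{100/101}/32$ to the left side of (18). It follows that
$$\sum_ih_i^{100/101}\le d+C_\delta d/L\le2d$$
for large $L$. ∎

**Proof of Theorem 1.** We first show, by induction on the depth, that every split uses admissible metrics. The metric $H^-$ of a segment is either $I$, or the metric $H_{R+1}$ of a chain of earlier splits. In both cases $\sum_i(h_i^-)^{100/101}\le2d$, by Proposition 7. The split uses only $H^-\le H\le H^+\le4H^-$, and all of these are admissible.

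Every split places at least one vector, so the recursion ends. It produces an ordering made up of the blocks $P$, separated by empty segments.

An empty segment has $p=q$. By (D2), this point is within $C_\delta$ in $\ell_\infty$ of its centre, which is the cut of its parent. By Proposition 7, that cut has norm $\lesssim L$. Every partial sum differs from the endpoint of some empty segment by a sum of at most $n_0$ vectors. Hence all partial sums are bounded by an absolute constant. Undoing the rescaling gives the bound $C\sqrt d$. ∎

## 7. Proof of Corollary 2

Reis and Rothvoss [10] proved that for every zonotope $Z\subseteq\mathbb R^d$ there is a zonotope $Z'$ with $O(d/\varepsilon^2)$ generators such that $(1-\varepsilon)Z\subseteq Z'\subseteq(1+\varepsilon)Z$. A zonoid is a limit of zonotopes. So if the unit ball $B$ is a zonoid, there is a $d\times m$ matrix $W$ with $m=O(d)$ and
$$B\subseteq W[-1,1]^m\subseteq2B .$$

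Given a zero-sum family $v_s\in B$, write $v_s=Ww_s$ with $w_s\in[-1,1]^m$. The mean $\bar w$ of the $w_s$ lies in $\ker W$. Apply Theorem 1 to the zero-sum family $(w_s-\bar w)/2$, and map the result back by $W$. All partial sums of the $v_s$ then lie in $O(\sqrt d)B$.

For $2\le p\le\infty$, the unit ball of $\ell_p^d$ is a zonoid, because its dual space embeds isometrically in $L_1$. This gives the upper bound for $\ell_p^d$.

The lower bound is classical, and we recall it for $d\ge2$. Let $k\in(d/2,d]$ be a power of two, and let $a_1,\dots,a_k$ be the columns of a $k\times k$ Hadamard matrix, scaled by $k^{-1/p}$. Add $k$ copies of $-\frac1k\sum_ja_j$ to obtain a zero-sum family in the unit ball.

In any ordering, consider a moment at which exactly half of the $a_j$ have been used. The partial sum is then $\sum_j(b_j-t)a_j$, where $t\in[0,1]$ and $b\in\{0,1\}^k$ has $k/2$ ones. Its Euclidean norm is at least $k^{1-1/p}/2$. Hence its $\ell_p$ norm is at least $\sqrt k/2$. ∎
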